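\documentclass[12pt,reqno]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\def\BZ{\mathbb Z}
\def\BQ{\mathbb Q}
\def\BR{\mathbb R}
\def\BC{\mathbb C}
\def\BP{\mathbb P}
\def\calC{\mathcal C}
\def\calE{\mathcal E}
\def\calF{\mathcal F}
\def\calH{\mathcal H}
\def\calK{\mathcal K}
\def\calL{\mathcal L}
\def\calP{\mathcal P}
\def\calR{\mathcal R}
\def\calS{\mathcal S}
\def\calV{\mathcal V}
\def\calW{\mathcal W}
\def\calX{\mathcal X}
\def\calY{\mathcal Y}
\def\calZ{\mathcal Z}
\def\s{\sigma}
\def\ga{\gamma}
\def\ve{\varepsilon}
\def\Om{\Omega}
\def\SL{\mathrm{SL}}
\def\GL{\mathrm{GL}}
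\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\diag{\operatorname{diag}}
\def\e{\mathbf e}
\def\sfb{\mathsf b}
\def\tq{\tilde q}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\sma#1#2#3#4{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}

\begin{document}
\title{A converse theorem for modular $q$-holonomic modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an arithmetic characterisation of the linear $q$-difference equations that are
modular in the sense of Garoufalidis and Wheeler. A semisimple equation over $\BC(q,t)$
is a direct summand of a modular one if and only if its singularities are torsion and its
curvatures at roots of unity have only finitely many characteristic polynomials. The rank
and the slopes are arbitrary, and no integral representation is assumed. We also show that
there are finitely many simple equations of each such type, that they are defined over
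$\overline\BQ$, and that the spectral curve of a modular equation has torsion
$K_2$-regulator.
\end{abstract}

\maketitle

{\footnotesize
\tableofcontents
}

\section{Introduction}

\subsection{Summary}
Garoufalidis and Wheeler~\cite{GW} call a linear $q$-difference equation \emph{modular}
when the $\SL_2(\BZ)$-cocycle formed from a fundamental solution continues across a real
half-line. This is a transcendental property. We show that it is controlled by finite
products of matrices at roots of unity.
\begin{itemize}
\item Up to direct summands, a semisimple equation is modular exactly when its
singularities are torsion and the spectral curves of its curvatures form a finite set
(Theorem~\ref{thm.main}).
\item A modular equation has the same spectral curve at almost all roots of unity, and the
regulator periods of this curve are rational multiples of $\pi^2$ (Theorem~\ref{thm.nec}).
\item The simple equations with given spectral curves and bounded torsion singularities are
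finite in number and defined over $\overline\BQ$ (Theorem~\ref{thm.fin}).
\end{itemize}

\subsection{Motivation}
Modular equations were introduced to explain the matrix-valued quantum modular forms of
complex Chern--Simons theory~\cite{GZ}. Modularity is proved in~\cite{GW} for the
generalised $q$-hypergeometric equation, the Appell--Lerch equation and several equations
of the $4_1$ knot. Further cocycles were constructed by Wheeler~\cite{Wh} and by
Garoufalidis, Radchenko and Wheeler~\cite{GRW}. In these works the continuation comes from
an explicit integral, found for the family at hand. This leaves open the question
\begin{center}
\emph{Which linear $q$-difference equations are modular?}
\end{center}

For differential equations, the conjectures of Grothendieck and of Bombieri--Dwork predict
that global properties can be read from the $p$-curvatures. For $q$-difference equations
the primes are replaced by roots of unity. Di Vizio~\cite{DV} and Di
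Vizio--Hardouin~\cite{DH} proved that an equation with trivial curvatures has rational
solutions. Our answer is a local-to-global principle of the same kind:
\begin{center}
\emph{The spectra of the curvatures decide modularity.}
\end{center}

\subsection{Definitions}
Put $\e(x)=e^{2\pi ix}$, $q=\e(\tau)$, $t=\e(z)$ and $\Lambda=\BZ+\tau\BZ$. Let $\s$ be the
shift $t\mapsto qt$ and let $\calW=\BC(q,t)\langle\s^{\pm1}\rangle$. By a \emph{module} we
mean a $\calW$-module $M$ of finite dimension $r$ over $\BC(q,t)$. A basis turns $M$ into a
system
\be
\s X=AX,\qquad A\in\GL_r(\BC(q,t)).
\ee
We write $\s^nX=A_nX$, so that $A_n(t,q)=A(q^{n-1}t,q)\cdots A(t,q)$ for $n>0$.
For $\ga=\sma abcd\in\SL_2(\BZ)$ we set
\[
j=c\tau+d,\qquad (\tilde z,\tilde\tau)=\ga(z,\tau)=\Big(\frac zj,\frac{a\tau+b}{j}\Big),
\qquad \tilde t=\e(\tilde z),\quad \tq=\e(\tilde\tau).
\]
Let $\BC'=\BC\setminus(-\infty,0]$, and for $c\neq0$ let $\BC_\ga=\{\tau: j\in\BC'\}$. As
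usual $S=\sma0{-1}10$ and $T=\sma1101$. A \emph{fundamental matrix} is an invertible
meromorphic matrix $U(z,\tau)$ on $\BC\times(\BC\setminus\BR)$ with $U(z+1)=U(z)$ and
$U(z+\tau)=AU(z)$.

\begin{definition}[\cite{GW}]
\label{def.mod}
$M$ is \emph{modular} if there are a fundamental matrix $U$ and a diagonal weight $\kappa$
such that $\Om_\ga=U(\tilde z,\tilde\tau)\,j^{-\kappa}\,U(z,\tau)^{-1}$ extends
meromorphically to $\BC\times\BC_\ga$ for every $\ga$ with $c\ne0$.
\end{definition}

In~\cite{GW} it is also required that $U$ preserves the slope filtration and that the poles
of $\Om_\ga$ in $z$ lie in finitely many cosets of $\Lambda$. We do not use these
conditions, and the modular modules that we construct satisfy them. So our results hold
for either version of the definition.

With $\tilde A=A(\tilde t,\tq)$, the matrix $\Om=\Om_\ga$ satisfies
\be
\label{equiv}
\Om(z+\lambda)\,A_n(t,q)=\tilde A_{\tilde n}(\tilde t,\tq)\,\Om(z),\qquad
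\lambda=n\tau+m=j(\tilde n\tilde\tau+\tilde m).
\ee
For $\ga=S$ this amounts to the two equations
\be
\label{double}
\Om(z+\tau)A(t,q)=\Om(z),\qquad \Om(z-1)=A(\tilde t,\tq)\,\Om(z).
\ee

Now let $\zeta$ be a root of unity of order $n$. For almost all $\zeta$, meaning all but
finitely many, the \emph{curvature} $A_n(t,\zeta)$ is defined and invertible. It is
conjugate to $A_n(\zeta t,\zeta)$, and hence
\be
\det\big(y-A_n(t,\zeta)\big)=\chi_\zeta(t^n,y),\qquad \chi_\zeta(x,y)\in\BC(x)[y].
\ee
A change of basis alters only finitely many $\chi_\zeta$. The curve $\chi_\zeta=0$ is the
analogue of the arithmetic support of a $D$-module; see Kontsevich~\cite{Ko} and
Etingof~\cite{Et}.

\begin{definition}
\label{def.sf}
$M$ has \emph{torsion singularities} if, in some basis, $\delta A$ and $\delta A^{-1}$ are
Laurent polynomials in $t$, where $\delta=\prod_{i=1}^s(t^\ell-q^{k_i})$ for some integers
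$\ell\geq1$ and $k_i$. It is \emph{spectrally finite}, of \emph{type} $(\ell,s,\calX)$, if
moreover almost all $\chi_\zeta$ belong to a finite set $\calX$ of polynomials of degree
$r$ in $y$.
\end{definition}

\subsection{The converse theorem}

\begin{theorem}
\label{thm.main}
For a semisimple module $M$ the following are equivalent.
\begin{itemize}
\item[(a)] $M$ is spectrally finite.
\item[(b)] $M$ is a direct summand of a modular module $\hat M$.
\item[(c)] $M$ is a subquotient of a module for which~\eqref{double} has an invertible
meromorphic solution on $\BC\times\BC'$.
\end{itemize}
In {\rm(b)} one can take $\hat M$ semisimple, with fundamental matrices $U$ and $V$ of
weight $0$ that preserve the slope filtrations at $t=0$ and $t=\infty$ and have the same
cocycle. This cocycle satisfies $\Om_T=I$. In a suitable basis, the polar divisor of each
$\Om_\ga$ consists of curves $z\in\frac1{\ell'}\Lambda$, for a fixed integer $\ell'$, and
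of fibres $\tau=\mathrm{const}$.
\end{theorem}

Some comments are in order.

\noindent 1. Since $U$ and $V$ have the same cocycle, the monodromy $V^{-1}U$ of $\hat M$ is
a matrix of elliptic functions invariant under $\SL_2(\BZ)$.

\noindent 2. Direct summands cannot be avoided. The equation of $(-t;q)_\infty$ has
$\chi_\zeta=y-(1-(-1)^nx)^{-1}$. It is spectrally finite, but by Theorem~\ref{thm.nec} it is
not modular for the full modular group. Thus, with Definition~\ref{def.mod} taken
literally, modularity does not pass to submodules; compare~\cite[Lem.~1.3]{GW}.

\noindent 3. Condition (a) can be very easy to check. The $4_1$ equation of~\cite{GW} is
equivalent to the system $A=\sma{2-1/t}{-1}10$. The trace of $A_n(t,\zeta)$ is a polynomial
of degree $n$ in $1/t$ that depends only on $t^n$. Its two extreme terms give
$\chi_\zeta=y^2-(2-1/x)y+1$.

\noindent 4. Suppose that $A$ depends on parameters $\mathbf a$ and that
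$\chi_\zeta(x,y;\mathbf a)=\chi_1(x,y;\mathbf a^n)$. Then only finitely many $\chi_\zeta$
occur when the parameters are specialised to roots of unity times powers of $q$. Koroteev
and Smirnov~\cite{KS} prove this identity for the quantum difference equations of Nakajima
varieties. Theorem~\ref{thm.main} therefore connects their result to the modularity
expected in~\cite{GW} for quantum $K$-theory.

\noindent 5. An arbitrary spectrally finite module has spectrally finite composition
factors, and the theorem applies to each of them. We make no claim about extension classes,
which $\chi_\zeta$ does not see.

\subsection{The arithmetic of modular equations}

The implication from (c) to (a) has the following sharper form.

\begin{theorem}
\label{thm.nec}
Suppose that $M$ is modular, or only that~\eqref{double} has an invertible meromorphic
solution on $\BC\times\BC'$.
\newline
{\rm(a)} $M$ has torsion singularities. If $\s^r+\sum_{i<r}a_i(t,q)\s^i$ annihilates a
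cyclic vector, then the $a_i$ are regular at $q=1$, and for almost all $\zeta$
\[
\chi_\zeta(x,y)=\chi(x,y):=y^r+\sum_{i<r}a_i(x,1)y^i .
\]
{\rm(b)} Let $\calC$ be the normalisation of a component of multiplicity $m$ of the curve
$\chi=0$ in $(\BC^\times)^2$. For every loop in $\calC$ with base point $p_0$,
\be
\label{period}
\oint\log x\;d\log y-\log y(p_0)\oint d\log x\ \in\ \frac{(2\pi i)^2}{m}\,\BZ .
\ee
\end{theorem}

The left side of~\eqref{period} is the regulator of the symbol $\{x,y\}\in K_2$. So
modularity implies the period form of the quantisability condition of Gukov and
Su\l kowski~\cite{GS}.

\begin{theorem}
\label{thm.fin}
{\rm(a)} Up to isomorphism, there are only finitely many simple spectrally finite modules
of a given type.
\newline
{\rm(b)} Every simple spectrally finite module is defined over $\overline\BQ(q,t)$.
\newline
{\rm(c)} The class of simple subquotients of modular modules is stable under all field
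automorphisms of $\BC$.
\end{theorem}

\subsection{Method and earlier work}
For non-real $\tau$, a $q$-difference system is equivalent to filtered vector bundle data on
the elliptic curve $\BC/\Lambda$. This statement is due to Kontsevich and Soibelman. It is
proved by Bridgeland and van der Put~\cite{BP}, using work of Sauloy~\cite{Sa} and of van
der Put and Reversat~\cite{PR}. It attaches to each $\ga$ a transform $\ga_*$ from
$q$-systems to $\tq$-systems. In Section~\ref{sec.transform} we continue this transform
across the real line, by a matrix version of the monodromization of Buslaev and
Fedotov~\cite{BF} in the spirit of Faddeev's modular double~\cite{Fa}. Solutions at
$|q|=1$ are also constructed in~\cite[Sec.~2]{GRW}.

There is no formal reason for $\ga_*M$ to depend algebraically on $\tq$, and proving that it
does is the main point. We show that $\ga_*M$ has coefficients of exponential type in a
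half-plane, with a type independent of $\ga$. Each root of unity $\tq$ of order $n$ imposes
equations of degree $O(n)$ on these coefficients. An auxiliary polynomial of degree
$O(n^{3/2})$ takes care of all roots of unity of order at most $n$. There are about $n^2$ of
these, so Carlson's theorem forces the polynomial to vanish identically on the transform.
This scheme is modelled on the Schneider--Lang method~\cite{La}.

It is conjectured in~\cite{GW} that the modules of proper $q$-hypergeometric sums are
modular. Theorem~\ref{thm.main} suggests a converse, which is a $q$-analogue of the
Bombieri--Dwork conjecture and which we do not prove.

\begin{conjecture}
Every simple spectrally finite module is a subquotient of the module of a proper
$q$-hypergeometric sum whose parameters are roots of unity times rational powers of $q$.
\end{conjecture}

\section{A review of linear $q$-difference equations}

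\subsection{Preliminaries}
\label{sub.prelim}
We also use systems over $K(t)$ for other fields of constants $K\ni q$ of characteristic
zero, with $q$ not a root of unity. A morphism $A\to A'$ is a matrix $G$ over $K(t)$ with
$\s(G)A=A'G$. The following facts are standard. Cyclic vectors exist. Spaces of morphisms
are finite dimensional over $K$ and commute with extension of $K$. Such extensions preserve
semisimplicity, and they preserve simplicity when $K$ is algebraically closed.

Let $\calK_D$ be the field of meromorphic functions of $\tau$ on a disc $D$. Evaluation at
$\tau$ embeds a given countable subfield of $\calK_D$ in $\BC$ for all $\tau$ outside a
countable set. We call such $\tau$ \emph{generic}, and enlarge the countable set whenever
needed. A basis of a space of morphisms over $\calK_D$ thus specialises to a basis at
generic $\tau$.

Next let $F$ be a discretely valued field with an isometric automorphism $\s$, possibly of
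finite order. A system $A\in\GL_r(F)$ is \emph{bounded} if $\sup_{n\geq0}|A_n|<\infty$.
Equivalently, $\s$ maps some lattice of the corresponding module into itself.

\begin{lemma}
\label{lem.lattice}
(a) If $\s^r+\sum a_i\s^i$ annihilates a cyclic vector, then
$\lim|A_n|^{1/n}=\max_i|a_i|^{1/(r-i)}$. In particular, the system is bounded if and only
if all $|a_i|\le1$.
\newline
(b) Suppose that $\s$ fixes a uniformiser $\varpi$ and acts trivially on the residue field.
Then the characteristic polynomial of $\s$ on $L/\varpi L$ is the same for all lattices $L$
with $\s L\subset L$.
\end{lemma}

\begin{proof}
Part (a) is the Newton polygon formula for the spectral radius~\cite[Sec.~14.4]{Ke}. For
(b), the lattices $L'+\varpi^kL$ reduce us to the case $\varpi L\subset L'\subset L$. Then
$L/\varpi L$ and $L'/\varpi L'$ are both built from the two pieces $L/L'$ and
$L'/\varpi L$.
\end{proof}

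\subsection{Singularities}
Call an orbit $t_0q^\BZ$ in $\overline{\BC(q)}{}^\times$ \emph{regular} if
$A_{n+n'}(q^{-n'}t)$ is regular and invertible at $t_0$ for all large $n,n'$. Otherwise
call it \emph{singular}. There are finitely many singular orbits.

\begin{lemma}
\label{lem.sing}
If every singular orbit satisfies $t_0^\ell\in q^\BZ$ for some $\ell\geq1$, then $M$ has
torsion singularities. Subquotients of spectrally finite modules are spectrally finite.
\end{lemma}

\begin{proof}
Having torsion singularities means that $M$ contains a $\BC(q)[t^{\pm1}]$-lattice which
agrees with its image under $\s$ away from the points with $t^\ell\in q^\BZ$. On a regular
orbit, powers of $\s$ match the standard local lattices at the two far ends. These
therefore extend uniquely to a $\s$-invariant family of local lattices, which differs from
the standard family at finitely many points. This proves the first claim. A lattice of the
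required kind induces one on each subquotient. Finally, $\chi_\zeta$ is multiplicative in
an exact sequence for almost all $\zeta$, and a polynomial has finitely many monic
divisors.
\end{proof}

\subsection{Normal forms}

\begin{lemma}
\label{lem.nf}
There are diagonal rational matrices $\mu,\nu$, an integer $p\geq1$, a ring $\calR$
obtained from $\BC[q^{\pm1}]$ by inverting one polynomial, and
$\hat G_0\in\GL_r(\calR(\!(t)\!))$ such that
\[
t^\nu\,\s(\hat G_0)A\hat G_0^{-1}\,t^{-\nu}=t^\mu\hat A,\qquad
\hat A\in\GL_r(\calR[[t^{1/p}]]),\qquad \hat A\mu=\mu\hat A .
\]
\end{lemma}

\begin{proof}
Over $\BC(q)(\!(t)\!)$ the module is a direct sum of modules with one slope
each~\cite[Sec.~14.4]{Ke}. On a summand of slope $\mu_0$ use a cyclic basis and
$\nu=\diag(0,-\mu_0,-2\mu_0,\dots)$. This proves the lemma with $\BC(q)$ in place of
$\calR$. Truncate the gauge transformation at a high order. Choose $\calR$ so that this
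truncation, $A$ and $\hat A(0)$ are defined and invertible over it. The remaining
off-diagonal blocks vanish to high order, and are removed by successive approximation.
Since the slopes differ, each step divides only by a diagonal block, so no new denominators
appear.
\end{proof}

Regard $\hat G=t^\nu\hat G_0$ as a formal function of $z$. For integers $c,d$ and
$j=c\tau+d$, iteration gives
\be
\label{nf}
\hat G(z+j)\,A_c\,\hat G(z)^{-1}=t^{c\mu}\hat J,\qquad
\hat J(0)=\e(d\nu)\,q^{\mu c(c-1)/2}\,\big(q^\nu\hat A(0)\big)^c ,
\ee
where $\hat J$ is an invertible power series in $t^{1/p}$ that commutes with $\mu$. Let
$\vartheta_i(q)$ be the eigenvalues of $q^\nu\hat A(0)$. The matrix $\e(\nu)$ has finite
order. On each block it commutes with $\hat A(0)$ up to a root of unity, because
$t^{-\nu}t^\mu\hat At^\nu$ is single-valued. So for real $\tau$ the eigenvalues of
$\hat J(0)$ have absolute values $|\vartheta_i(q)|^c$.

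The same holds at $t=\infty$. We call $q_0\in\BC^\times$, and any $\tau_0$ above it,
\emph{good} if both normal forms specialise at $q_0$, and if $A^{\pm1}$ specialise at all
$q$ near $q_0$ with their poles in $\BC^\times$ confined to a compact set. All but finitely
many $q_0$ are good.

\subsection{Bundles on the elliptic curve}
\label{sub.RH}
Fix a non-real $\tau$ and a system $A$ over $\BC(t)$. A local solution is a meromorphic
vector $X$ on a $\Lambda$-invariant open set with $X(z+n\tau+m)=A_n(t)X(z)$. The local
solutions that are holomorphic for $\Im z\gg0$ form a vector bundle $\calE_0$ on
$\BC/\Lambda$. Those holomorphic for $\Im z\ll0$ form a bundle $\calE_\infty$, and the two
bundles have the same meromorphic sections. A nonzero vector in a fibre has the
\emph{order}
\be
\label{ord}
\lim\frac{|\Im\tau|\,\log|X(z)|}{\pi(\Im z)^2},
\ee
where $z$ tends to the relevant end in its $\Lambda$-orbit.

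This limit exists and defines the slope filtration of~\cite{Sa}. To see this for $|q|<1$ at
$t=0$, apply a high truncation of $\hat G$. Split the resulting matrix into blocks, with
the larger entries of $\mu$ in the first block. The equation
$Y=A_{22}^{-1}\big(Y(qt)(A_{11}+A_{12}Y)-A_{21}\big)$ for an invariant graph is a
contraction on a small disc. Solving these equations gives a convergent block upper
triangular form, with diagonal blocks $t^{\mu_i}$ times units and $\mu_1>\mu_2>\cdots$. A
vector whose last nonzero block is the $i$-th has order $-\mu_i$, and this is the slope of
the corresponding graded piece of $\calE_0$. The other cases follow by inverting $t$ or
$\s$. The argument also shows that the filtered bundles of a module $M$ vary holomorphically
near every good non-real $\tau$.

We use the following result~\cite[Thm.~1.2]{BP}. \emph{The functor
$A\mapsto(\calE_0,\calE_\infty)$ is an equivalence from systems over $\BC(t)$ to pairs of
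generically identified vector bundles on $\BC/\Lambda$, each filtered with graded pieces
that are semistable bundles of strictly increasing slope.}

The map $z\mapsto\tilde z$ identifies the elliptic curves of $\tau$ and $\tilde\tau$. We
obtain rank-preserving equivalences $\ga_*$ from $q$-systems to $\tq$-systems, with
$(\ga\ga')_*\cong\ga_*\ga'_*$ and $T_*=\mathrm{id}$. A morphism from the bundles of $A$ to
those of a $\tq$-system $\tilde A$ will be called a \emph{$\ga$-morphism}. It is given by a
meromorphic matrix $\Om(z)$ that satisfies~\eqref{equiv} and maps $\calE_0$ and
$\calE_\infty$ to their counterparts without raising orders.

Call a meromorphic matrix \emph{tempered} if, in every strip parallel to $i\sqrt j\,\BR$, it
has finitely many poles and grows at most exponentially.

\begin{lemma}
\label{lem.temp}
If $\Om$ satisfies~\eqref{equiv} and $\Om^{\pm1}$ are tempered, then $\Om$ is a
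$\ga$-isomorphism.
\end{lemma}

\begin{proof}
In a wide strip, every $\Lambda$-orbit has points tending to infinity in both directions.
Along the strip, $\Im z$ and $\Im\tilde z$ tend to $\pm\infty$ together, and
$(\Im z)^2/\Im\tau=(\Im\tilde z)^2/\Im\tilde\tau+O(|z|)$. So $\Om^{\pm1}$ preserve
holomorphy at each end and preserve the limit~\eqref{ord}.
\end{proof}

\section{Proof of Theorem~\ref{thm.nec}}

Let $\Om$ be an invertible meromorphic solution of~\eqref{double}. For all integers $n$ and
$k$,
\be
\label{iter}
\Om(z+n\tau-k)\,A_n(t,q)=A_k(\tilde t,\tq)\,\Om(z).
\ee

\subsection{The spectral curve}
Let $\calK$ be the field of meromorphic functions of $z\in\BC$, and let $\tau_0=k/n$ in
lowest terms with $n>0$. The shift $z\mapsto z+n\tau-k$ acts on
$\calK(\!(\tau-\tau_0)\!)$ by Taylor expansion. It fixes $\tau-\tau_0$ and is trivial on the
residue field. Let $M(\tau_0)$ be the system with matrix $A_n$ for this shift. If
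$M(\tau_0)$ is bounded, Lemma~\ref{lem.lattice}(b) attaches to it a polynomial in $y$, whose
coefficients we regard as functions of $nz$. If $\zeta=\e(\tau_0)$ is good, then
$M(\tau_0)$ is bounded and its polynomial is $\chi_\zeta(\e(nz),y)$.

Boundedness and the polynomial do not change under $\tau_0\mapsto\tau_0+1$. For $\tau_0>0$,
Equation~\eqref{iter} and the substitution $(z,\tau)\mapsto(\tilde z,\tilde\tau)$ identify
$M(\tau_0)$ with $M(-1/\tau_0)$, and $nz=k\tilde z$ at $\tau_0$. By the Euclidean algorithm,
these moves connect every rational number to $0$. Hence all $M(\tau_0)$ are bounded and have
the same polynomial. Lemma~\ref{lem.lattice}(a) at $\tau_0=0$ shows that the $a_i$ are
regular at $q=1$. The lattice spanned by the cyclic basis then shows that the common
polynomial is $\chi$.

\subsection{The singularities}
Let $\e(z_i(\tau))$ be algebraic functions of $q$ that represent the singular orbits. Take a
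generic real $\tau>0$, which is in particular irrational, and any $z_0\in\BC$. There are
infinitely many points $\lambda_\pm=n_\pm\tau-k_\pm\in[0,1]$ with $\pm n_\pm$ and
$\pm k_\pm$ large. We may choose them so that $\Om$ is regular and invertible at
$z_0+\lambda_\pm$. Equation~\eqref{iter} for $\lambda_+-\lambda_-$ then shows that the orbit
of $z_0$ is singular for $A(t,q)$ if and only if the orbit of $z_0/\tau$ is singular for
$A(\tilde t,\tq)$.

An interval contains uncountably many such $\tau$. So for each $i$ there are $i',n,m$ with
\[
z_i(\tau)=\tau z_{i'}(-1/\tau)+n\tau+m
\]
identically on an interval. It follows that $z_i''(\tau)=\tau^{-3}z_{i'}''(-1/\tau)$. The two
second derivatives are algebraic over $\BC(q)$ and $\BC(\tq)$ respectively, whereas
$\tau,q,\tq$ are algebraically independent. Hence $z_i''=0$ for all $i$, say
$z_i=\alpha_i\tau+\beta_i$. Here $\alpha_i\in\BQ$ because $\e(z_i)$ is algebraic, and then
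$\beta_i=m-\alpha_{i'}\in\BQ$. Lemma~\ref{lem.sing} completes the proof of (a).

\subsection{The periods}
Replace $\Om(z,\tau)$ by $\Om(z,\tau+1)$. This is meromorphic near $\tau=0$, and with
$(\tilde z,\tilde\tau)=\big(\frac z{1+\tau},\frac\tau{1+\tau}\big)$ it satisfies
\be
\label{parab}
\Om(z+\tau)A(t,q)=A(\tilde t,\tq)\,\Om(z),\qquad \Om(z+\tau+1)A(t,q)=\Om(z).
\ee
By (a), in a cyclic basis $A\in\GL_r(\BC(t)[[\tau]])$. Extend scalars to
$\BC(\calC)[[\tau]]$, with $x=t$. The shift is the identity modulo $\tau$, so successive
approximation splits $A$ into two blocks. Modulo $\tau$, the first block has size $m$ and the
single eigenvalue $y$, and the second does not have the eigenvalue $y$.

Apply this gauge transformation at $(z,\tau)$ and at $(\tilde z,\tilde\tau)$. Then $\Om$
becomes a Laurent series in $\tau$ whose coefficients are meromorphic on the covering
$\{(p,z)\in\calC\times\BC: x(p)=\e(z)\}$. It is block diagonal, since the leading coefficient
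of an off-diagonal block would intertwine two matrices with no common eigenvalue. Let
$\omega$ be the leading coefficient of the determinant of its first block. We have
$\tilde z=z-\tau z+O(\tau^2)$ and $\tilde\tau=\tau+O(\tau^2)$. Taking determinants of the
first blocks in~\eqref{parab} gives
\[
d\log\omega=-m\,z\,d\log y,\qquad \omega(p,z+1)=y^{-m}\,\omega(p,z).
\]
Integrating the first identity along a lift of the loop and using the second
gives~\eqref{period}. \qed

\section{The modular transform on the cut plane}
\label{sec.transform}

\subsection{Equations with almost constant coefficients}
For $\Re\sfb>0$ let $\Pi=\{u: 0<\Re u<\Re\sfb\}$, and let $H^2(\Pi)$ be its Hardy space.

\begin{lemma}
\label{lem.frame}
Let $J_0\in\GL_r(\BC)$ have no eigenvalue on the spiral $-e^{\sfb\BR}$. There is $\ve>0$ with
the following property. If $J:i\BR\to\GL_r(\BC)$ satisfies $\|J-J_0\|_\infty<\ve$, then there
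is a holomorphic invertible matrix $F$ on $\Pi$ with
\[
F(u+\sfb)=J(u)F(u)\quad(u\in i\BR),\qquad \frac{F^{\pm1}-1}{\cos(\pi u/\sfb)}\in H^2(\Pi).
\]
It depends holomorphically on $\sfb$ and $J$. The number $\ve$, and bounds for the norms in
the variable $u/\sfb$, depend only on $J_0$ and $\arg\sfb$, locally uniformly. If $J$ and $J'$
agree on a half-line, then $F^{-1}F'$ extends holomorphically over the corresponding end of
the cylinder $\BC/\sfb\BZ$.
\end{lemma}

\begin{proof}
Write $f(u)=\int_\BR\hat f(\xi)e^{u\xi}d\xi$. Then $f\in H^2(\Pi)$ if and only if
$(1+|e^{\sfb\xi}|)\hat f\in L^2$. The operator $f\mapsto f(u+\sfb)+J_0f(u)$ is multiplication
by $e^{\sfb\xi}+J_0$, so it is an isomorphism from $H^2(\Pi)$ to $L^2(i\BR)$. A Neumann series
shows the same for $J$, with an inverse that is holomorphic in the parameters. Solve
\[
f(u+\sfb)+J(u)f(u)=\frac{1-J(u)}{\cos(\pi u/\sfb)}
\]
and put $F=1+\cos(\pi u/\sfb)f$. This satisfies the equation, and $F(\sfb/2)=1$.

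The spiral is invariant under inversion, so the same construction gives a solution $F^\vee$
for $(J^{-1})^t$. The product $(F^\vee)^tF$ has equal $L^1_{\rm loc}$ boundary values on the
two edges of $\Pi$. It is therefore a holomorphic function of $\e(u/\sfb)\in\BC^\times$.
Divided by $\cos^2(\pi u/\sfb)$ it is integrable near both ends of $\Pi$, which excludes a
singularity at $0$ or $\infty$. Hence $(F^\vee)^tF=1$. The same argument at one end proves the
last claim. Uniformity follows by rescaling $u$.
\end{proof}

Suppose that $J^{\pm1}$ extend holomorphically to a neighbourhood of width $2|\sfb|$ of part of
the line. There $F$ continues across the edges of $\Pi$, by Morera's theorem. The mean value
inequality then bounds $F^{\pm1}$ on the closed strip by a constant times
$e^{\pi|\Im(u/\sfb)|}$ times the local supremum of $1+|J^{\pm1}|$.

\subsection{Frames at the ends}
\label{sub.ends}
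Consider an equation $f(Z+h)=P(Z)f(Z)$ with $h\in\BC'$. Put $\sfb=\sqrt h$ and
$Z=Z_0+\sfb u$, and suppose that $P^{\pm1}$ are holomorphic near the line $u\in i\BR$. Gluing
the edges of $\Pi$ by $P$ defines a vector bundle $E$ on $\BC/h\BZ$. Its global sections
continue to meromorphic solutions on $\BC$. Those of $E^*$ continue to meromorphic row vectors
with $g(Z+h)P(Z)=g(Z)$.

Suppose that near one end of the line
\be
\label{endform}
G(Z+h)\,P(Z)\,G(Z)^{-1}=\e(\mu Z)\,J(Z),
\ee
where $\mu$ is real diagonal and $J$ is close to a constant $J_*$ that commutes with $\mu$. For
real $\alpha$ put $\Theta=\e(\mu u^2/2+\alpha u/\sfb)$. The substitution $f=G^{-1}\Theta f_1$
turns the equation into $f_1(u+\sfb)=J_1f_1(u)$, with
\be
\label{J1}
J_1=\Theta^{-1}\,\e\big(\mu(Z_0-h/2)-\alpha\big)J\;\Theta .
\ee
On the line, conjugation by $\Theta$ is unitary and fixes $J_*$. So $J_1$ is close to the
constant $\e(\mu(Z_0-h/2)-\alpha)J_*$. Keep $J_1$ on a half-line and replace it by this constant
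elsewhere. When Lemma~\ref{lem.frame} applies, $G^{-1}\Theta F$ is a frame of $E$ near that end.

\subsection{The transform near a good point}

\begin{proposition}
\label{prop.local}
Let $M$ be any module, let $c\neq0$, and let $\tau_0\in\BC_\ga$ be good. There are a disc
$D\ni\tau_0$, a matrix $\tilde A\in\GL_r(\calK_D(\tilde t))$ and an invertible meromorphic
matrix $g$ on $\BC\times D$ such that $g$ is a $\ga$-isomorphism from $A$ to $\tilde A$ for
generic non-real $\tau\in D$.
\end{proposition}

\begin{proof}
Use Section~\ref{sub.ends} with $Z=z$, $h=j$ and $P=A_c$. The poles of $A_c^{\pm1}$ form a
discrete subset of a horizontal band, so we can choose $Z_0$ such that the line avoids them for
$\tau$ near $\tau_0$. By~\eqref{nf}, a high truncation $G$ of $\hat G$
satisfies~\eqref{endform}, with $c\mu$ in place of $\mu$ and with $J\to\hat J(0)$ as $t\to0$.
Choose $\alpha$ so that the spiral is avoided, and start the half-line far enough out. This
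gives a frame near $\tilde t=0$ that is holomorphic in $\tau$, and similarly one near
$\tilde t=\infty$. These frames and their inverses grow at most exponentially along the strip,
locally uniformly in $\tau$. They extend $E$ to $\BP^1\times D$.

After shrinking $D$, a sufficiently positive twist of $E^*$ is generated by global sections.
Let the rows of $g$ be $r$ generically independent such sections, and put
\be
\label{tsigma}
\tilde\s g=g(z+a\tau+b)\,A_a(t,q),\qquad \tilde A=(\tilde\s g)\,g^{-1}.
\ee
The rows of $\tilde\s g$ satisfy the same equation as those of $g$, so $\tilde A$ has period
$j$ and~\eqref{equiv} holds for $g$. The equation carries the growth bounds to every parallel
strip. Hence $g^{\pm1}$ are tempered for generic $\tau$, and $\tilde A$ is meromorphic on
$\BP^1\times D$, that is, rational in $\tilde t$. Now apply Lemma~\ref{lem.temp}.
\end{proof}

\section{The modular transform at a cusp}

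In this section $M$ is spectrally finite of type $(\ell,s,\calX)$, with a basis as in
Definition~\ref{def.sf}. Call $\ga$ \emph{admissible} if $c>0$, the point $\zeta=\e(-d/c)$ is
good, and $\chi_\zeta\in\calX$. This holds whenever $c$ is large. A quantity is \emph{uniform}
if it depends only on the type. Implied constants may depend on $M$ and $\ga$. Near the cusp
$-d/c$ we use the variable
\[
N=\frac ac-\tilde\tau=\frac1{cj}.
\]

\begin{proposition}
\label{prop.cusp}
There are uniform $k$, $C$ and $\Delta\in\BC[\tq,\tilde t]$, monic in $\tilde t$, with the
following property. For each admissible $\ga$ there are a number $R$ and matrices $B,B'$ of
Laurent polynomials in $\tilde t$ with exponents in $[-k,k]$. Their coefficients are
holomorphic and $O(e^{C|N|})$ on $\Re N>R$, their determinants are not identically zero, and
$\tilde A=\Delta^{-1}B'B^{-1}$ satisfies the following.
\begin{itemize}
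\item[(i)] For generic non-real $N$ we have $\tilde A\cong\ga_*A$.
\item[(ii)] If $N$ is rational and $\det B\ne0$ at $N$, then the characteristic polynomial of
the curvature of $\tilde A$ at the root of unity $\tq$ belongs to $\calX$.
\item[(iii)] For $n\geq0$ the matrix $\Delta_n\tilde A_nB$ is a Laurent polynomial in
$\tilde t$, where $\Delta_n=\prod_{i=0}^{n-1}\Delta(\tq,\tq^i\tilde t)$.
\end{itemize}
\end{proposition}

\subsection{A patching lemma}
Fix $H,C\geq1$, $0<\ve<1/10$ and $R\geq4/\ve$. On $Y=\{(w,N)\in\BC/\BZ\times\BC:\Re N>R\}$ put
\[
\rho=|N|+\sqrt{|N|^2+(\Im w)^2}.
\]
Let $\Re N_0>R$. A \emph{box} with centre $N_0$ is the set of points of $Y$ with
$|N-N_0|<\ve|N_0|$ that satisfy one of the following conditions:
\begin{itemize}
\item $\big|\Im w-\eta|N_0|\big|<\ve|N_0|$, for a given $\eta\in[-H-1,H+1]$ (a \emph{middle}
box);
\item $\pm\Im w>H|N_0|$, for a given sign (an \emph{end} box).
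\end{itemize}

\begin{lemma}
\label{lem.patch}
Let $E$ be a holomorphic vector bundle of rank $r$ on $Y$ with a holomorphic frame on each box.
Suppose that all transition matrices have norm at most $e^{C|N|}$. Then $E$ is generated by
global sections that are $O(e^{C'\rho})$ in these frames on $\Re N>R+1$, where $C'$ depends
only on $r,H,C,\ve$.
\end{lemma}

\begin{proof}
The constants $C_i$ below depend only on $r,H,C,\ve$. The Levi form of $\rho$ is positive
definite, homogeneous of degree $-1$ in $(\Im w,N)$, and at least $|dN|^2/4|N|$. By compactness
it is at least $(|dw|^2+|dN|^2)/C_0|N|$ where $|\Im w|\le2(H+2)|N|$.

Define the core of a box by replacing $\ve$ by $\ve/2$ and, for an end box, $H$ by $H+1$. The
cores cover $Y$. Take a locally finite family of boxes $\beta$, with centres $N_\beta$, whose
cores still cover. Choose smooth functions $0\le\psi_\beta\le1$ that vanish on the core, equal
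$1$ near the boundary of $\beta$ in $Y$, and have second derivatives at most
$C_1|N_\beta|^{-2}$. For an end box, take $\psi_\beta$ independent of $w$ on
$\pm\Im w>(H+1)|N_\beta|$. On the total space of $E^*$ put
\[
\Phi(\xi)=\max_\beta\big(\log|\xi|_\beta-4C|N_\beta|\,\psi_\beta+C_2\rho\big),
\]
where $|\cdot|_\beta$ is the norm in the frame of $\beta$, and $\beta$ runs over the boxes that
contain the base point. For large $C_2$ every term is plurisubharmonic. A term with
$\psi_\beta=1$ is smaller than any term with $\psi_{\beta'}=0$. Hence $\Phi$ is
plurisubharmonic and logarithmically homogeneous, and
$\big|\Phi-\log|\xi|_\beta\big|\le C_3\rho$.

By the Oka--Grauert principle, $E$ has a global frame $e_1,\dots,e_r$. The same construction on
$\det E$ gives a plurisubharmonic function $\Psi$ on $Y$ with
$\big|\Psi-\log|e_1\wedge\dots\wedge e_r|_\beta\big|\le C_4\rho$. In the coordinates $\e(w)$,
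$N$ and $\xi(e_i)$, the set $\{\Phi<0\}$ is a pseudoconvex domain in $\BC^{r+2}$. A vector $v$
in a fibre of $E$ is a linear function on one fibre of this domain. The Ohsawa--Takegoshi
theorem~\cite{OT,Oh}, applied twice, extends it to a holomorphic function $\phi$ with
\[
\int_{\Phi<0}\frac{|\phi|^2e^{-2\Psi}}{(1+|\e(w)|^2)^2(1+|N|^2)^2}<\infty .
\]
The part of $\phi$ that is linear in $\xi$ satisfies the same bound, and is a section $f$ of $E$
through $v$. Pass to the fibre coordinates of a box $\beta$. The Jacobian cancels $e^{-2\Psi}$
up to a factor $e^{\pm2C_4\rho}$, and the fibre contains the ball of radius $e^{-C_3\rho}$. So
$\int_\beta|f|_\beta^2e^{-C_5\rho}$ is bounded independently of $\beta$. The mean value
inequality on unit balls finishes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop.cusp}}
The letter $C$ denotes uniform constants, and $R$ is enlarged as we go. All gauge
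transformations may depend on $M$ and $\ga$. They affect only implied constants and $R$.

\medskip\noindent{\bf Step 1. The bundle.}
Put $h=1/N$, $Z=cz$ and $w=\tilde z=NZ$. Write $P(Z,h)=A_c(t,q)$ and $\chi=\chi_\zeta$. The
shift $z\mapsto z+j$ is $Z\mapsto Z+h$, and
\[
\det\big(y-P(Z,0)\big)=\chi(\e(Z),y).
\]
For fixed $n$, the poles of $A_n^{\pm1}$ lie at points $z\in\frac1\ell\Lambda$, and in the
$Z$-plane they are within $O(h)$ of $\frac1\ell\BZ$. Take $Z_0=1/2\ell$. Since
$|\arg\sqrt h|\le\pi/4$, the line $Z_0+i\sqrt h\,\BR$ has distance more than $1/3\ell$ from
$\frac1\ell\BZ$. So $P^{\pm1}$ and $A_a$ are holomorphic on the strip $\Sigma$ of points within
$1/4\ell$ of this line. Section~\ref{sub.ends} gives a holomorphic bundle $E$ on $Y$. On
$\Sigma$, the functions $\rho$ and $|N|(1+|Z|)$ are uniformly comparable.

\medskip\noindent{\bf Step 2. Transport.}
Let $Q$ be a compact set disjoint from $\frac1\ell\BZ$. Let $\varrho$ exceed the absolute values
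of the roots of $\chi(\e(Z),y)$ and of their inverses on $Q$. By the spectral radius formula and
compactness, there is $m$ with $\|P(Z,0)^{\pm m}\|<\varrho^m$ on $Q$. Grouping the factors into
blocks of length $m$, we get for small $h$ that
\be
\label{transport}
\big(P(Z+(n-1)h,h)\cdots P(Z,h)\big)^{\pm1}=O(\varrho^n)
\ee
as long as the arguments stay in $Q$. The rate $\varrho$ depends only on $\chi$ and $Q$.

\medskip\noindent{\bf Step 3. Frames on the end boxes.}
We treat the upper end; the lower one is the same. By~\eqref{nf} at $j=0$, the roots of $\chi$
near $x=0$ are $x^{\mu_i}y_i^\circ(x)$. Here $y_i^\circ$ is holomorphic in $x^{1/r!}$ and
$|y_i^\circ(0)|=|\vartheta_i(\zeta)|^c$. The same formula holds at every good root of unity
$\zeta'$, and $\calX$ is finite. So $\log|\vartheta_i(\zeta')|\to0$ as the order of $\zeta'$
grows. By continuity $|\vartheta_i|=1$ at all good points of the unit circle. Thus
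$|y_i^\circ(0)|=1$.

Put $J_*=\diag(y_i^\circ(0))$. Choose $\alpha$ so that the unitary matrix
$J_0=\e(\mu Z_0-\alpha)J_*$ does not have the eigenvalue $-1$. The spiral $-e^{\sfb\BR}$ meets
the unit circle only at $-1$. Lemma~\ref{lem.frame} therefore applies to $J_0$ for all
$|\arg\sfb|\le\pi/4$, with a uniform constant $\ve_0$. Choose a uniform $H_0$ such that, on
$\Im Z\geq H_0-1>0$, the $y_i^\circ$ are holomorphic and within $\ve_0/4$ of $y_i^\circ(0)$, and
roots with different $\mu_i$ are distinct.

We now construct a gauge transformation on this whole region. Take $p$ divisible by $r!$, and
view the region as a punctured closed disc in the variable $t^{1/p}$. Consider the vectors $v$
that are holomorphic on the punctured disc and meromorphic at $0$, and for which
$\hat G(t,\zeta)v$ is a power series. They form a free module over the holomorphic functions on
the disc. By~\eqref{nf}, the spectral projectors of $P(Z,0)$ for the different values of $\mu_i$
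preserve this module, and $x^{-\mu_i}P(Z,0)$ is an automorphism of the corresponding summand. Its
eigenvalues are holomorphic, so it has a triangularising basis. Rescaling the basis by constants
makes the part above the diagonal as small as we wish.

We obtain a holomorphic gauge transformation $G_1=\hat B\,\hat G(t,\zeta)$, where $\hat B$ is an
invertible power series commuting with $\mu$, such that $x^{-\mu}G_1P(Z,0)G_1^{-1}$ is within
$\ve_0/3$ of $J_*$. Let $G$ be $G_1$ plus a high truncation of
$\hat B\,(\hat G(t,q)-\hat G(t,\zeta))$. Then $G$ agrees with $\hat B\hat G(t,q)$ to high order
at $0$, and $G\to G_1$ on compact annuli as $h\to0$. So $\det G/\det G_1$ is holomorphic on the
full disc, and it tends to $1$ by the maximum principle. In the same way, using~\eqref{nf},
\[
J=\e(-\mu Z)\,G(Z+h)\,P(Z,h)\,G(Z)^{-1}
\]
is holomorphic at $0$ and is within $\ve_0/2$ of $J_*$ on $\Im Z\geq H_0$ for small $h$.

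For a box with centre $N_0$, apply Section~\ref{sub.ends} with the half-line
$\Im u\geq2(H_0+1)|N_0|^{1/2}$. For a suitable uniform $H$ this gives a holomorphic frame of $E$
on the end box. On the strip $\Pi$ this frame and its inverse are $O(e^{C\rho})$. Indeed, this
holds for $\Theta^{\pm1}$ and $F^{\pm1}$, while $G^{\pm1}=O(e^{K|Z|})$ for some $K$, and we may
take $R>K$.

Two such frames have the same $G$ and $\Theta$. By the last claim of Lemma~\ref{lem.frame}, their
transition matrix is holomorphic at $\tilde t=0$. By the maximum principle it is $O(e^{C|N|})$ on
the whole overlap.

\medskip\noindent{\bf Step 4. Frames on the middle boxes.}
Let $(\varphi,\eta)\in[-\frac\pi2,\frac\pi2]\times[-H-1,H+1]$. Choose a point $Z_*$ within
$1/10\ell$ of the line $Z_0+ie^{i\varphi/2}\BR$, with $\Im(e^{-i\varphi}Z_*)=\eta$, near which
the roots $y_i(Z)$ of $\chi(\e(Z),y)$ are holomorphic. This is possible because the branch points
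are discrete. Choose $\alpha$ so that $J_0=\e(-\alpha)\diag(y_i(Z_*))$ has no negative eigenvalue.
Let $\ve_0$ be the constant of Lemma~\ref{lem.frame} for $J_0$ and $\arg\sfb$ near $0$. Take a
disc around $Z_*$, of radius less than $1/10\ell$, on which the $y_i$ vary by less than
$\ve_0/4$. All these choices depend only on $\chi$ and $\ell$.

As in Step 3, there is a holomorphic $G$ on the disc that makes $P(Z,0)$ triangular with a small
part above the diagonal. For small $h$, the matrix $\e(-\alpha)G(Z+h)P(Z,h)G(Z)^{-1}$ is then
within $\ve_0/2$ of $J_0$. Put $Z=Z_*+e^{i\varphi}u$ and $\sfb=e^{-i\varphi}h$. Apply
Lemma~\ref{lem.frame} to this matrix on the part of the line $u\in i\BR$ in the disc, extended by
$J_0$. Then $G^{-1}\e(\alpha u/\sfb)F$ is a holomorphic frame of $E$ for
$(\arg h,\Im w/|N|)$ in a neighbourhood of $(\varphi,\eta)$ that depends only on $\chi$ and
$\ell$. The frame and its inverse are $O(e^{C|N|})$ on the corresponding part of the strip.

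Finitely many of these neighbourhoods cover the rectangle. So for a uniform $\ve$, every middle
box carries one of these frames. To compare such a frame with another one, or with an end frame,
we move by at most $C|N|$ steps inside a uniformly bounded part of $\Sigma$.
By~\eqref{transport}, all transition matrices are $O(e^{C|N|})$.

\medskip\noindent{\bf Step 5. The matrices $B$ and $B'$.}
After enlarging $C$ and $R$, Lemma~\ref{lem.patch} applies to $E$ and to $E^*$. Let the columns of
$f$ be $r$ generically independent sections of $E$, and the rows of $g$ be $r$ generically
independent sections of $E^*$, all of size $O(e^{C\rho})$. Define $\tilde\s g$
by~\eqref{tsigma}. Its argument is $Z'=Z-1+ah/c$. For $Z\in\Sigma$ we have
\be
\label{back}
g(Z')=g(Z'+nh)\,P(Z'+(n-1)h,h)\cdots P(Z',h),
\ee
where $0\le n\le C|N|$ is chosen so that $Z'+nh$ lies in the closed strip $\Pi$ of Step 1.

The path in~\eqref{back} can meet only the poles of $P$ near the points $-i/\ell$ with
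$0\le i<\ell$. A pole near $-i/\ell$ has $\tilde t^\ell=\tq^{\,i}$, because
$\ell w\in\BZ+\tilde\tau\BZ$ and $\tilde\tau=a/c-N$. The product $\prod_{m<c}\delta(q^mt)$ clears
the denominators of $P$. At $h=0$ it is a polynomial of degree $\ell s$ in $\e(Z)$. So these
poles have total order at most $\ell s$. With
\[
\Delta=\prod_{i=0}^{\ell-1}\big(\tilde t^\ell-\tq^{\,i}\big)^{\ell s},
\]
the operator $\Delta\tilde\s$ therefore preserves the holomorphic sections of $E^*$. Put
\[
B=gf,\qquad B'=\Delta\,(\tilde\s g)f .
\]
These are holomorphic on $Y$, and $\tilde\s g=\tilde Ag$ with $\tilde A=\Delta^{-1}B'B^{-1}$.

For a uniform $H_1$ and $|\Im w|\geq H_1|N|$, the path in~\eqref{back} lies in $|\Im Z|\geq H_0$.
In the gauge of Step 3 each factor has norm at most $e^{C(1+|Z|)}$, so the product is
$O(e^{C\rho})$. The factor $A_a$ is $O(e^{K|Z|})$ for some $K<R$. Hence $B$ and $B'$ are
$O(e^{C\rho})$ for $|\Im w|\geq H_1|N|$. It follows that they are Laurent polynomials in
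$\tilde t$ of uniformly bounded degree. Cauchy's estimate on the circle $\Im w=H_1|N|$ shows that
their coefficients are $O(e^{C|N|})$.

It remains to check the three properties. Both $g$ and $g^{-1}=fB^{-1}$ are tempered, so (i)
follows from Lemma~\ref{lem.temp}. For (ii), let $n$ and $\tilde n=nj$ be the denominators of
$\tau$ and $\tilde\tau$. Equation~\eqref{equiv} with $\lambda=0$ reads
$gA_n=\tilde A_{\tilde n}g$, and $t^n=\tilde t^{\tilde n}$. The characteristic polynomial in
question is thus $\chi_{\e(\tau)}$, which lies in $\calX$ when $R$ is large. Finally,
$\Delta_n\tilde A_nB=((\Delta\tilde\s)^ng)f$ is rational in $\tilde t$ and holomorphic on
$\BC^\times$, which gives (iii). \qed

\section{Algebraicity of the modular transform}

\begin{proposition}
\label{prop.alg}
For each type there is a nonzero operator $\calL=\sum_{n\geq0}c_n(t,q)\s^n$ with
$c_n\in\BC[q,t]$ such that $\sum_nc_n(\tilde t,\tq)\tilde A_n=0$ for every $M$ of that type and
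every admissible $\ga$, with $\tilde A$ as in Proposition~\ref{prop.cusp}.
\end{proposition}

We drop the tildes in this section. Let $\calP$ be the affine space of pairs $(B,B')$ of matrices
of Laurent polynomials with exponents in $[-k,k]$, and put $A=\Delta^{-1}B'B^{-1}$. Each $M$ and
each admissible $\ga$ give a holomorphic map $N\mapsto(q,B,B')$ from a half-plane to
$\BC^\times\times\calP$, with $q=\e(a/c-N)$. We call it an \emph{arc}.

Let $\calV$ be an irreducible component of the Zariski closure of the union of all arcs. Every
arc lies in some component, and the arcs that lie in $\calV$ are Zariski dense in $\calV$. The
fibres $\calV_\zeta$ over $\zeta\in\BC^\times$ have pure dimension $m=\dim\calV-1$.

Let $\zeta$ have order $n$, and consider the condition that $\chi_\zeta$, computed from $A$,
belongs to $\calX$. The curvature is a product of $n$ factors. Clearing denominators gives a
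closed set $\calH_\zeta\subset\calP$, defined by equations of degree $O(n)$, whose points with
$\det B\neq0$ are exactly those that satisfy the condition.

\subsection{An auxiliary polynomial}

\begin{lemma}
\label{lem.aux}
For infinitely many roots of unity $\zeta$, some irreducible component of $\calV_\zeta$ lies in
$\calH_\zeta$.
\end{lemma}

\begin{proof}
Suppose that this fails for all $\zeta$ of order at least $n_0$. Let $n_1$ be large. We first find
a polynomial $Q(q,B,B')$ of degree $D=O(n_1^{3/2})$ that is not identically zero on $\calV$ and
vanishes on $\calV_\zeta\cap\calH_\zeta$ for all $\zeta$ of order $n\in[n_0,n_1]$.

If $m=0$ these sets are empty and we take $Q=1$. Otherwise, cut $\calV_\zeta$ by a general linear
combination of the equations of $\calH_\zeta$. By B\'ezout's theorem,
$\calV_\zeta\cap\calH_\zeta$ lies in a variety of pure dimension $m-1$ and degree $O(n)$. The
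Hilbert function of a reduced variety of pure dimension $m-1$ is at most its degree times
$\binom{D+m-1}{m-1}$; see~\cite{Ch}. There are at most $n$ roots of unity of order $n$, so
altogether we impose $O(n_1^3D^{m-1})$ linear conditions. The polynomials of degree at most $D$
restrict to a space of dimension at least $\binom{D+m+1}{m+1}$ on $\calV$. So $Q$ exists once
$D^2$ is a large multiple of $n_1^3$.

Take an arc in $\calV$, and a coefficient $Q_0$ of $\det B$ that is not identically zero on it.
Along the arc, $QQ_0$ is holomorphic in a half-plane and is $O(e^{C'(D+r)|N|})$, where
$C'=\max(C,2\pi)$ does not depend on the arc. By Proposition~\ref{prop.cusp}(ii), it vanishes at
every $N$ for which $q$ has order in $[n_0,n_1]$. These $N$ fill $n_2$ classes $\theta_i+\BZ$ in
the half-plane, where $n_2\sim3n_1^2/\pi^2$.

Choose $n_1$, independently of the arc, so that $\pi n_2>C'(D+r)$. Then
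$QQ_0/\prod_i\sin\pi(N-\theta_i)$ is holomorphic and of exponential type in a half-plane, and it
decays exponentially along a vertical line. By Carlson's theorem~\cite{Bo} it is zero. So $Q$
vanishes on every arc in $\calV$, and hence on $\calV$. This is a contradiction.
\end{proof}

\subsection{Rigidity}
Let $W$ be a normal irreducible variety over $\BC$ or $\overline\BQ$, projective and surjective
over the punctured $q$-line. Let $L$ be its function field and let $A\in\GL_r(L(t))$. A prime
divisor $\Xi$ of $W$ is \emph{horizontal} if it dominates the $q$-line. Its valuation then extends
to a $\s$-invariant Gauss valuation of $L(t)$.

\begin{lemma}
\label{lem.rigid}
(a) Suppose that $A$ is unbounded at a horizontal $\Xi$. Then for almost all $\zeta$, of order
$n$ say, and for every component $W'$ of $W_\zeta$, some coefficient of $\chi_\zeta$ has a pole
of order at least $n/r$ along a prime divisor of $W'$.
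\newline
(b) Suppose that $A$ is bounded at every horizontal $\Xi$. Suppose also that there are
$B\in\GL_r(L(t))$ and nonzero polynomials $\Delta_n(q,t)$ with constant coefficients such that
$\Delta_nA_nB$ has entries in $L[t^{\pm1}]$ for all $n\geq0$. Then there is a nontrivial relation
$\sum c_n(t,q)A_n=0$, where the $c_n$ are polynomials with constant coefficients.
\end{lemma}

\begin{proof}
(a) Choose a cyclic vector. By Lemma~\ref{lem.lattice}(a), some $a_i$ has negative valuation at
$\Xi$. Only finitely many nonzero elements of $L$ occur as coefficients of $A$, of the $a_i$, of
the change of basis and of the determinants. By Stein factorisation, $\Xi$ meets every component
$W'$ of a general fibre. At the generic point of a component of $\Xi\cap W'$, the fibre is smooth
and transversal to $\Xi$, and these elements have no zeros or poles other than $\Xi$. So for
almost all $\zeta$ the cyclic vector specialises to $W'$, and $a_i$ has negative valuation along a
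prime divisor of $W'$. Apply Lemma~\ref{lem.lattice}(a) to the specialised system. Since
$A_{nn'}=A_n^{n'}$ there, $A_n$ has an eigenvalue of valuation at most $-n/r$. This proves (a).

(b) The $\Delta_n$ have norm $1$ at every horizontal $\Xi$. For all but finitely many $\Xi$ we
have $|A|,|B|\le1$, and so $|A_nB|\le1$. At the others $|A_nB|$ is bounded. Hence the coefficients
of all $\Delta_nA_nB$ are rational functions on the generic fibre of $W$ with poles bounded by one
divisor. That fibre is normal and projective, so they span a finite dimensional space over the
rational functions of $q$. The matrices $A_nB$ are therefore linearly dependent over the rational
functions of $q$ and $t$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.alg}]
Let $W$ be the normalisation of the fibrewise projective closure of $\calV$. By
Lemma~\ref{lem.aux}, for infinitely many $\zeta$ the polynomial $\chi_\zeta$ is constant on some
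component of $W_\zeta$. By Lemma~\ref{lem.rigid}(a), $A$ is bounded at every horizontal divisor.
For each $n$, property (iii) of Proposition~\ref{prop.cusp} is a constructible condition that holds
on a dense subset of $\calV$. So it holds at the generic point. Lemma~\ref{lem.rigid}(b) now gives
an operator that works for all arcs in $\calV$. Let $\calL$ be a common left multiple of these
operators over the finitely many components.
\end{proof}

\section{Proof of Theorems~\ref{thm.main} and~\ref{thm.fin}}

In Theorem~\ref{thm.main}, (b) clearly implies (c), and (c) implies (a) by Theorem~\ref{thm.nec}
and Lemma~\ref{lem.sing}. It remains to deduce (b) and the additional properties from (a). These
are stable under direct sums, so from now on $M$ is simple and spectrally finite. We write
$M_\tau$ for its specialisation at a generic non-real $\tau$, which is semisimple.

\subsection{The orbit is finite}
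\label{sub.orbit}
Let $\calL$ be the operator of Proposition~\ref{prop.alg}. The isomorphism classes of composition
factors of $\calW/\calW\calL$ over $\overline{\BC(q)}$ form a finite Galois set. This is the same
as a finite covering $\calY$ of the $q$-line minus a finite set. The components of $\calY$
correspond to the composition factors over $\BC(q)$. For generic $\tau$, the fibre $\calY_\tau$ is
a set of pairwise non-isomorphic simple systems over $\BC(t)$.

For $\ga\in\SL_2(\BZ)$ and generic non-real $\tau$, let $\calY^\ga_\tau$ be the set of simple
summands of $\ga_*M_{\ga^{-1}\tau}$. Put $\calZ_\tau=\bigcup_\ga\calY^\ga_\tau$. By construction,
\be
\label{Zinv}
\ga'_*\,\calY^\ga_\tau=\calY^{\ga'\ga}_{\ga'\tau},\qquad \ga_*\calZ_\tau=\calZ_{\ga\tau}.
\ee

\begin{lemma}
\label{lem.orbit}
There is a union $\calZ$ of components of $\calY$ whose fibre at every generic non-real $\tau$ is
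$\calZ_\tau$.
\end{lemma}

\begin{proof}
First let $\ga$ be admissible. By Propositions~\ref{prop.cusp}(i) and~\ref{prop.alg}, the module
$\ga_*M_{\ga^{-1}\tau}$ is a quotient of $(\calW/\calW\calL)^r_\tau$ for generic $\tau$ in a left
half-plane. So $\calY^\ga_\tau\subset\calY_\tau$ there.

Now use Proposition~\ref{prop.local}. On each of its discs, assign to every local branch of $\calY$
the dimension over $\calK_D$ of its space of morphisms to $\tilde A$. At generic non-real points
this is its multiplicity in $\ga_*M_{\ga^{-1}\tau}$, so the numbers agree on overlaps. They define a
locally constant function on the pullback of $\calY$ to
$\ga(\BC_\ga)=\BC\setminus[a/c,\infty)$ minus a closed discrete set. This base is connected. The
sum of the ranks, counted with these multiplicities, is $r$ in the half-plane and hence everywhere.
So the sets $\calY^\ga_\tau$ are the fibres of a subcovering $\calY^\ga$ over this base.

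Over the upper half-plane there are only finitely many subcoverings, and $T$ permutes them. So
$\calY^\ga$ has some period $m\geq1$ there. By connectedness it has period $m$ on its whole domain,
and it extends periodically over $\BC$ minus a discrete set. The matrices $T^k\ga$ are admissible,
and the $\calY^{T^k\ga}$ are the translates of $\calY^\ga$. Their union has period $1$, so it is the
pullback of a union of components of $\calY$.

It remains to see that an arbitrary $\ga'$ contributes nothing new. Choose an admissible $\ga$ such
that $\ga''=\ga'\ga^{-1}$ has nonzero lower left entry. By~\eqref{Zinv} and periodicity,
$\calY^{\ga'}=\calY^{\ga''T^{mk}\ga}$ for all $k\in\BZ$. The lower left entry of $\ga''T^{mk}\ga$
is a nonconstant affine function of $k$. So this matrix is admissible for some $k$.
\end{proof}

Let $M_1,M_2,\dots$ be the finitely many simple modules that correspond to the components of
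$\calZ$. Taking $\ga=1$ shows that $M$ is one of them. In particular $M$ is a composition factor
of $\calW/\calW\calL$, and $\calL$ depends only on the type. This proves
Theorem~\ref{thm.fin}(a).

\subsection{The cocycle}
By Tsen's theorem, the endomorphism algebra of $M_i$ is commutative. So over $\overline{\BC(q)}$
the module $M_i$ is a sum of pairwise non-isomorphic simple modules, all of the same rank $r_i$.
Define
\[
\hat M=\bigoplus_iM_i^{\oplus r_i}.
\]
It contains $M$ as a direct summand. Each element of $\calZ_\tau$ occurs in $\hat M_\tau$ with
multiplicity equal to its rank. By~\eqref{Zinv}, $\ga_*\hat M_\tau\cong\hat M_{\ga\tau}$. We now use
this choice of multiplicities to make the isomorphisms canonical.

From now on $A$ is a matrix of $\hat M$. Choose $n_0$ such that $A^{\pm1}$ are regular at $t=q^n$
for $n\geq n_0$. Consider the $\BC(q)$-space of sequences $(v_n)_{n\geq n_0}$ with
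$v_{n+1}=A(q^n,q)v_n$. The endomorphism algebra of the system acts on it. Over
$\overline{\BC(q)}$, a simple constituent of rank $r_i$ contributes an $r_i\times r_i$ matrix
algebra to this algebra, and $r_i$ copies of its standard representation to the space. So the space
is free of rank one. Being a generator is a nonempty open condition, and we fix a generator $v$
defined over $\BC(q)$.

For generic non-real $\tau$, the sequence $v(q)$ is a vector in the fibre at $z=0$ of $\calE_0$ if
$\Im\tau>0$, and of $\calE_\infty$ if $\Im\tau<0$. Hence there is a \emph{unique} $\ga$-morphism
$\Om_\ga(\cdot,\tau)$ from $A(t,q)$ to $A(\tilde t,\tq)$ that sends $v(q)$ to $v(\tq)$, and it is an
isomorphism. Uniqueness gives
\be
\label{cocycle}
\Om_{\ga\ga'}(z,\tau)=\Om_\ga(\ga'(z,\tau))\,\Om_{\ga'}(z,\tau),\qquad \Om_T=I .
\ee

\begin{lemma}
For $c\ne0$, the matrices $\Om_\ga(\cdot,\tau)$ are the generic values of a meromorphic function on
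$\BC\times\BC_\ga$.
\end{lemma}

\begin{proof}
Let $\tau_0\in\BC_\ga$ be good, and take $g$ and $\tilde A$ from Proposition~\ref{prop.local}. Let
$G_i$ be a basis over $\calK_D$ of the morphisms from $\tilde A$ to $A(\tilde t,\tq)$. For generic
non-real $\tau$, the $G_ig$ form a basis of the $\ga$-morphisms. Fix a lattice vector $\lambda$ as
in~\eqref{equiv} with $n,\tilde n\geq n_0$. Every $\ga$-morphism is regular at $z=\lambda$, and
$\Om_\ga=\sum x_iG_ig$ is determined by
\[
\sum_ix_i\,(G_ig)(\lambda,\tau)\,v_n(q)=v_{\tilde n}(\tq).
\]
This linear system has coefficients in $\calK_D$ and a unique solution at generic $\tau$. So
$x_i\in\calK_D$. The resulting local meromorphic functions agree at generic $\tau$, and therefore
they glue.

Now let $\tau_0\in\BC_\ga$ be arbitrary. Its $\SL_2(\BZ)$-orbit is infinite modulo $\BZ$. So there
is $\ga'$ such that $\ga'\tau_0$ is good and both $\ga'$ and $\ga\ga'^{-1}$ have nonzero lower left
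entry. Changing the sign of $\ga'$ if necessary, we have $\tau_0\in\BC_{\ga'}$. Then
$\ga'\tau_0\in\BC_{\ga'^{-1}}\cap\BC_{\ga\ga'^{-1}}$. By~\eqref{cocycle},
$\Om_\ga=(\Om_{\ga\ga'^{-1}}\Om_{\ga'^{-1}}^{-1})\circ\ga'$ is meromorphic near
$\BC\times\{\tau_0\}$.
\end{proof}

By~\eqref{cocycle}, the $\Om_\ga$ with $c=0$ are meromorphic on $\BC\times(\BC\setminus\BR)$. Since
$\Om_S$ solves~\eqref{double}, Theorem~\ref{thm.nec} shows that $\hat M$ has torsion singularities.
Choose a basis in which the poles of $A^{\pm1}$ lie in $\frac1{\ell'}\Lambda$. Away from these
points, the sections of $\calE_0$ are exactly the holomorphic local solutions, both for $\tau$ and
for $\tilde\tau$. So a $\ga$-morphism has no poles there. This gives the stated polar divisor.

\subsection{Fundamental matrices}
We work over the upper or the lower half-plane. Let $\calF$ be a step of the filtration of
$\calE_0$, and let $k\geq0$. Let $\calS$ be the sheaf on the half-plane of meromorphic solutions
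$X(z,\tau)$ that, for generic $\tau$, are sections of $\calF$ with at most a pole of order $k$ at
the origin. Near a good point, $\calF$ is a holomorphic bundle on a family of elliptic curves
(Section~\ref{sub.RH}). By Grauert's coherence theorem, $\calS$ is there a free module of finite
rank over the meromorphic functions of $\tau$.

The cocycle makes $\calS$ equivariant under $\SL_2(\BZ)$, and every orbit contains good points. So
$\calS$ is locally free everywhere. For large $k$ it spans $\calF$ generically near one point, and
then everywhere by connectedness. It descends to the quotient by the principal congruence subgroup
$\Gamma(3)$. On this noncompact Riemann surface, every locally free sheaf of modules over the
meromorphic functions is free. Hence $\calF$ is generically spanned by meromorphic solutions with
$X\circ\ga=\Om_\ga X$ for all $\ga\in\Gamma(3)$.

The meromorphic sections of $\calF$ with this invariance form a vector space over the field of
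meromorphic functions invariant under $\Gamma(3)\ltimes\BZ^2$. The finite group $\SL_2(\BZ/3\BZ)$
acts faithfully on this field and semilinearly on the space. By Galois descent there is a basis
invariant under $\SL_2(\BZ)$. Choosing such bases compatibly with the filtration gives a
filtration-preserving fundamental matrix $U$ with
\[
U(\ga(z,\tau))=\Om_\ga(z,\tau)\,U(z,\tau)\qquad(\ga\in\SL_2(\BZ)).
\]
The same argument for $\calE_\infty$ gives $V$. This completes the proof of
Theorem~\ref{thm.main}. \qed

\subsection{Fields of definition}
It remains to prove parts (b) and (c) of Theorem~\ref{thm.fin}. Let $A$ again be a matrix of $M$ as
in Definition~\ref{def.sf}. Its coefficients lie in the function field of a normal projective
variety $W_0$ over $\overline\BQ$. Let $W$ be the product of $W_0$ with the punctured $q$-line. Only
finitely many $\chi_\zeta$ occur, so the orders of their poles along the prime divisors of $W_0$ are
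bounded. By Lemma~\ref{lem.rigid}(a), $A$ is bounded at every horizontal divisor of $W$.

Apply Lemma~\ref{lem.rigid}(b) with $B=1$ and $\Delta_n=\prod_{i<n}\delta(q^it)$, multiplied by a
power of $q$. It shows that $M$ is a composition factor of $\calW/\calW\calL'$ for a nonzero
operator $\calL'$ over $\overline\BQ[q,t]$. A simple module over $\overline\BQ(q,t)$ stays simple
over $\BC(q,t)$, since a proper submodule would specialise to one over $\overline\BQ$. So all
composition factors of $\calW/\calW\calL'$ are defined over $\overline\BQ(q,t)$, which proves (b).

By Theorem~\ref{thm.main}, the simple subquotients of modular modules are exactly the simple
spectrally finite modules. Definition~\ref{def.sf} is invariant under automorphisms of $\BC$, and
this proves (c). \qed

\end{document}
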